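\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\scal}{scal}

\begin{document}

\title[On the Hofer--Zehnder capacity when $b^+>1$]{On the Hofer--Zehnder capacity of symplectic 4-manifolds with $b^+>1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there exist closed symplectic 4-manifolds with $b^+>1$ and finite Hofer--Zehnder capacity. The examples include all rational symplectic forms on $S^1\times Y$, where $Y$ is a hyperbolic 3-manifold with $b_1(Y)>1$, and all rational symplectic forms on a certain homotopy $K3$ surface. The latter also carries a symplectic form for which some nonconstant Hamiltonian has no nonconstant periodic orbit. It follows that neither this property nor finiteness of the capacity is invariant under deformation, which answers a question of Usher. The holomorphic curves that bound the capacity come from real Seiberg--Witten equations on a fiber sum that is symplectic only in part.
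\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and statement of results}

A smooth function $H$ on a closed connected symplectic manifold $(X,\omega)$ determines a vector field $X_H$ by $\omega(\cdot,X_H)=dH$. Call $H$ {\it slow} if $X_H$ has no nonconstant periodic orbit of period at most 1. The {\it Hofer--Zehnder capacity} of $X$ is
\[
c_{HZ}(X,\omega)=\sup\{\max H-\min H \mid H \mbox{ is slow}\}.
\]
This is the convention of \cite{Usher}. The original definition \cite{HZ} allows fewer functions, so our upper bounds apply to it as well.

Hofer and Zehnder showed that when the capacity is finite, every Hamiltonian has periodic orbits on almost all of its levels \cite{HZ}. For closed manifolds, the general tool for proving finiteness is a theorem of Lu \cite[Corollary 1.19]{Lu}: the capacity is finite if $X$ is {\it GW-connected}, meaning that some Gromov--Witten invariant with two point constraints is nonzero. By work of Li and Liu \cite{LL1}, assembled in \cite[Theorem 1.2]{Usher}, this covers every symplectic 4-manifold with $b^+=1$.

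At the other extreme are the {\it aperiodic} forms, for which some nonconstant Hamiltonian has no nonconstant periodic orbit at all. These have infinite capacity. Zehnder found such forms on tori \cite{Zehnder}, and Usher found them on a great variety of 4-manifolds with $b^+>1$ \cite{Usher}. Usher points out that every closed 4-manifold known to have finite capacity has $b^+=1$, and that in every dimension the known closed examples are accounted for by Lu's theorem. This leaves a basic problem.

\begin{question}\label{q1}
Does any closed symplectic 4-manifold with $b^+>1$ have finite Hofer--Zehnder capacity?
\end{question}

Gromov--Witten invariants do not change along a path of symplectic forms, so they also cannot decide the following.

\begin{question}[Usher {\cite[Section 1]{Usher}}]\label{q2}
Must a deformation of an aperiodic symplectic form be aperiodic?
\end{question}

We answer both questions. Say that $\omega$ is {\it rational} if a positive multiple of $[\omega]$ is an integral class. Symplectic forms on an oriented manifold are assumed to induce the given orientation.

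\begin{theorem}\label{k3thm}
There is a smooth 4-manifold $X$ homeomorphic to the $K3$ surface such that:
\begin{enumerate}
\item Every rational symplectic form on $X$ has finite Hofer--Zehnder capacity.
\item $X$ carries an aperiodic symplectic form.
\end{enumerate}
\end{theorem}

Any symplectic form can be made rational by an arbitrarily small deformation. Together with Lu's theorem, this gives:

\begin{corollary}
Neither aperiodicity nor finiteness of $c_{HZ}$ is invariant under deformation of the symplectic form. There are closed symplectic manifolds of finite capacity that are not GW-connected.
\end{corollary}

A second family shows that finite capacity imposes no bound on $b^+$.

\begin{theorem}\label{hypthm}
Let $Y$ be a closed oriented hyperbolic 3-manifold with $b_1(Y)>1$. Then every rational symplectic form on $S^1\times Y$ has finite Hofer--Zehnder capacity.
\end{theorem}

Here $b^+(S^1\times Y)=b_1(Y)$. The product is symplectic if $Y$ fibers over the circle \cite{Th76}, and there are fibered hyperbolic 3-manifolds with arbitrarily large $b_1$ \cite{Agol13}.

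Both theorems are instances of one criterion. A {\it basic class} of a 4-manifold with $b^+>1$ is the first Chern class of a spin$^c$ structure with nonzero Seiberg--Witten invariant; we identify it with its Poincar\'e dual. A {\it virtual basic class} of $X$ is the image in $H_2(X;\R)$ of a basic class of a connected finite cover of $X$. We write $K$ for the canonical class.

\begin{theorem}\label{critthm}
Let $(X,\omega)$ be a closed, connected, minimal symplectic 4-manifold with $b^+(X)>1$ and $K^2=0$. Suppose that the virtual basic classes span a subspace of dimension at least $b^+(X)$. If $\omega$ is rational, then $c_{HZ}(X,\omega)<\infty$.
\end{theorem}

\begin{remark}
Usher raises the possibility that every rational form has finite capacity. We do not settle this. In particular Theorem \ref{critthm} says nothing about the standard $T^4$, whose only virtual basic class is zero.
\end{remark}

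\subsection{Holomorphic curves and the structural theorem}

The work closest to ours also extracts dynamics from curves produced by Seiberg--Witten theory. Chen \cite{Chen} used Taubes's curves to prove cases of the Weinstein conjecture. Fish and Hofer \cite{FH} showed how curves crossing a family of energy levels yield periodic orbits under an adiabatic stretching of the almost complex structure, and Prasad \cite{Prasad} combined this with curves through many points in manifolds with $b^+=1$. Recently Beiner \cite{Beiner} proved that the alternative ECH capacities, which measure the area of such curves, are finite when $b^+=1$ and infinite in the presence of a hypersurface as in Zehnder's example.

When $b^+>1$ the Seiberg--Witten invariants of $X$ supply no curves through prescribed points. Our main technical result is that such curves exist anyway, with a uniform bound on area, in the complement of sufficiently many symplectic tori.

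By a {\it $J$-curve} in an open set $V$ we mean a closed, locally integral 2-current in $V$ whose oriented tangent planes are almost everywhere complex lines. These are the usual holomorphic curves with positive multiplicities \cite{RT}, though we will not need their regularity. The {\it area} of a curve is the integral of $\omega$ over it.

\begin{theorem}\label{curvethm}
Let $(X,\omega)$ be a closed connected symplectic 4-manifold with $[\omega]$ integral and $b=b^+(X)>1$, and let $a$ be a positive integer. There is a constant $c_0=c_0(X,\omega,a)$ with the following property. Let $T_1,\dots,T_b$ be disjoint embedded symplectic tori of square zero and area $a$, linearly independent in $H_2(X;\R)$, and let $V\subset X$ be an open set whose closure misses them. Then for every compatible $J$ and any $N\geq1$ points of $V$, there is a $J$-curve in $V$ of area at most $c_0\sqrt N$ passing through these points.
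\end{theorem}

It is essential that $c_0$ depends neither on $J$ nor on the position of the tori. In the application the tori are holomorphic for an almost complex structure adapted to a Hamiltonian, and we have no control of their isotopy classes.

To prove Theorem \ref{curvethm} we sum $X$ along the tori with a fixed manifold $M$. The latter is chosen so that, with coefficients in a suitable flat real line bundle, the sum has the same $b^+$ as $M$. All the parameters needed for wall-crossing can then be realized by perturbations that are multiples of $\omega$ on the part coming from $X$. The equations are those of Tian--Wang \cite{TW} and Nakamura \cite{Nakamura}, and the passage from solutions to curves follows the plan of Taubes \cite{T96,T99}.

\subsection{Organization}

Section \ref{critsec} derives Theorem \ref{critthm} from Theorem \ref{curvethm}. Theorems \ref{k3thm} and \ref{hypthm} are proved in Section \ref{exsec}, and Theorem \ref{curvethm} in Section \ref{curvesec}.

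\section{Proof of Theorem \ref{critthm}}\label{critsec}

We use two standard properties of $J$-curves throughout. By {\it monotonicity}, the mass of a curve in a small ball of radius $\rho$ centered on its support is at least a constant times $\rho^2$, locally uniformly in $J$. By {\it compactness} \cite[4.2.17]{Federer}, if $J_n\to J$ smoothly then $J_n$-curves of locally bounded mass subconverge to a $J$-curve. Monotonicity implies that every limit of points on these curves lies on the limit curve.

Rescale $\omega$ to be integral, and put $b=b^+(X)$.

\subsection{Slow Hamiltonians}

The first lemma is a version for currents of the adiabatic stretching in \cite{FH}.

\begin{lemma}\label{slowlemma}
If $H$ is slow, there is a nonempty open set of compatible $J$ with the following property. For every open interval $I\subset H(X)$, a $J$-curve in $H^{-1}(I)$ that meets $H^{-1}(t)$ for all $t\in I$ has area at least $\frac12(|I|-1)$.
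\end{lemma}

\begin{proof}
By Sard's theorem there is a compact set $\cR\subset H(X)$ of regular values whose complement in $H(X)$ has measure at most $\frac12$. Fix a compatible $J_1$. Near $H^{-1}(\cR)$ put $Z=\nabla H/|\nabla H|^2$ and $\lambda=\omega(Z,\cdot)$, and let $\xi$ be the symplectic complement of the span of $Z$ and $X_H$. Then $\lambda(X_H)=1$ and $\omega=dH\wedge\lambda+\omega_\xi$, where $\omega_\xi$ is the component on $\xi$. Choose a compatible $J_\ep$ on $X$ such that, on a fixed neighborhood of $H^{-1}(\cR)$,
\[
J_\ep(\ep Z)=X_H\qquad\mbox{and}\qquad J_\ep|_\xi=J_1|_\xi.
\]
Both $dH\wedge\lambda$ and $\omega_\xi$ are nonnegative on $J_\ep$-complex lines there. We claim that for small $\ep$ the following holds with $J=J_\ep$.
\begin{itemize}
\item[$(*)$] If $\tau\in\cR$, every $J$-curve in $H^{-1}(\tau-\ep,\tau+\ep)$ that meets $H^{-1}(\tau)$ has area greater than $\ep$.
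\end{itemize}

Suppose there are counterexamples $C_n$ with $\ep_n\to0$ and $\tau_n\to\tau$. Let $Y=H^{-1}(\tau)$. Identify $(-1,1)\times Y$ with $H^{-1}(\tau_n-\ep_n,\tau_n+\ep_n)$ by sending $(t,y)$ to the image of $y$ under the flow of $Z$ for time $\tau_n-\tau+\ep_nt$. Then $dH=\ep_n\,dt$, while $\lambda$ and $\omega_\xi$ converge to the pullbacks of their restrictions to $Y$. The $J_{\ep_n}$ converge to a structure preserving $\xi$ and taking $\partial_t$ to $X_H$. We have
\[
C_n(dt\wedge\lambda)\le1\qquad\mbox{and}\qquad C_n(\omega_\xi)\le\ep_n.
\]
So a subsequence converges to a nonzero curve $C$ with $C(dt\wedge\lambda)\le1$ and $C(\omega_\xi)=0$. The second condition says that $C$ is tangent to $\partial_t\wedge X_H$.

Almost every slice $C_t$ is therefore an integral 1-cycle in $Y$ positively tangent to $X_H$. Since $d\lambda(\partial_t,\cdot)=0$, evaluating $C$ on the forms $d(h(t)\lambda)$ shows that $C_t(\lambda)$ is almost everywhere constant. Hence $0<C_t(\lambda)\le\frac12$. An integral 1-cycle decomposes without cancellation into closed Lipschitz curves \cite[4.2.25]{Federer}, and here these are periodic orbits of period at most $\frac12$. This contradiction proves the claim.

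Fix such an $\ep<\frac14$. By compactness, $(*)$ remains true for all $J$ near $J_\ep$. The set of $\tau\in\cR$ with $(\tau-\ep,\tau+\ep)\subset I$ is compact and has measure at least $|I|-1$. It therefore contains at least $(|I|-1)/2\ep$ points at mutual distance at least $2\ep$, and we apply $(*)$ at each of them.
\end{proof}

\subsection{Holomorphic tori}

Taubes proved that on a closed symplectic 4-manifold with $b^+>1$ the class $K$ is basic \cite{T94}, and that if $\kappa$ is basic then $\frac12(K+\kappa)$ is represented by a possibly empty $J$-curve for every compatible $J$ \cite[Theorem 1.3]{T96}. Since $-\kappa$ is also basic, the same holds for $\frac12(K-\kappa)$.

\begin{lemma}\label{torilemma}
Under the hypotheses of Theorem \ref{critthm} there is an integer $a_0$ such that, for generic compatible $J$, there are $b$ disjoint embedded $J$-holomorphic tori of square zero and area at most $a_0$ whose classes are linearly independent.
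\end{lemma}

\begin{proof}
For generic $J$, a simple irreducible closed curve $C$ of genus $g$ satisfies
\begin{equation}\label{adj}
K\cdot C\le g-1,\qquad C^2+K\cdot C=2g-2+2\delta,
\end{equation}
where $\delta\ge0$ vanishes only if $C$ is embedded \cite{MS}. Thus $C^2\ge g-1+2\delta$. As $X$ is minimal, $C^2\geq0$, and so any two $J$-curves have nonnegative intersection number.

Fix $b$ independent virtual basic classes. Let $p_*\kappa$ be one of them, where $p$ is a cover of degree $d$. Applying Taubes's theorem to $p^*J$ and projecting to $X$, we obtain $J$-curves in the classes $\frac12(dK\pm p_*\kappa)$. Their sum represents $dK$. Let $\mathcal C$ be the set of irreducible components obtained from all $b$ classes. These span a subspace of dimension at least $b$, and their areas are bounded by the largest of the numbers $dK\cdot[\omega]$.

Every curve pairs nonnegatively with $K$, and $K^2=0$, so $K\cdot C=0$ for $C\in\mathcal C$. If $C,C'\in\mathcal C$, then $0\le C\cdot C'\le dK\cdot C'=0$ for a suitable $d$. So the members of $\mathcal C$ are disjoint and have square zero. Now \eqref{adj} gives $g=1$ and $\delta=0$.
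\end{proof}

\subsection{The bound on the capacity}

\begin{proof}[Proof of Theorem \ref{critthm}]
Let $a=a_0!$ and let $c_0$ be the constant of Theorem \ref{curvethm}. Choose $N$ so that $a_1=c_0\sqrt N$ satisfies $a_1<N-2$. Suppose that $H$ is slow and
\[
\max H-\min H>b(2a_0+2)+(b+1)(N+1)(2a_1+2).
\]
We will reach a contradiction. Choose a generic $J$ in the open set of Lemma \ref{slowlemma}. By that lemma, $H$ maps each torus of Lemma \ref{torilemma} onto an interval of length at most $2a_0+1$.

Each of these tori has area $a/n$ for some integer $n$, and has a symplectic product neighborhood $T^2\times D^2$. Replace it by the braided torus $\{(x,y,z)\mid z^n=\ep e^{2\pi ix}\}$, which is symplectic and represents $n$ times its class. For small $\ep$ we obtain tori $T_1,\dots,T_b$ as in Theorem \ref{curvethm}, with each $H(T_i)$ an interval of length at most $2a_0+2$. Hence $H(X)$ contains an open interval $I$ of length $(N+1)(2a_1+2)$ whose closure misses every $H(T_i)$.

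Choose values $t_1<\dots<t_N$ in $I$ spaced $2a_1+2$ apart, and a point on each of these levels. Theorem \ref{curvethm} gives a $J$-curve $C$ in $H^{-1}(I)$ of area at most $a_1$ through the points. By Lemma \ref{slowlemma}, $C$ misses a level $u_j\in(t_j,t_{j+1})$ for each $j<N$. For $1\le j\le N-2$, the part of $C$ between the levels $u_j$ and $u_{j+1}$ is a nonzero integral cycle in $X$, so its area is a positive integer. Therefore $a_1\ge N-2$, which is false.
\end{proof}

\section{Applications and examples}\label{exsec}

\subsection{A homotopy $K3$ surface}

\begin{proof}[Proof of Theorem \ref{k3thm}]
Write the $K3$ surface as the symplectic fiber sum of two rational elliptic surfaces \cite{Gompf}. The neck of the sum is the product of $T^3$, with coordinates $(x,y,\theta)$, and an interval with coordinate $\mu$. After scaling, the form there is $dx\wedge dy+d\mu\wedge d\theta$. Place the three coordinate 2-tori $T_1,T_2,T_3$ of $T^3$ at three different values of $\mu$. These are the fiber and the two rim tori, and they are regular fibers of three disjoint nuclei (see \cite{GM} and \cite[Section 3.1]{GS}). In particular their classes are independent.

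It follows that every constant 2-form on $T^3$, pulled back to a smaller neck containing the tori, extends to a closed form on $K3$. As in \cite{Usher}, we add a small form of this kind to obtain a symplectic form given on the neck by
\[
dx\wedge dy+\ep_1\,dy\wedge d\theta+\ep_2\,d\theta\wedge dx+d\mu\wedge d\theta,
\]
with $\ep_1,\ep_2$ irrational. All three tori are now symplectic. The characteristics of each hypersurface $\{\mu=\mbox{const}\}$ have direction $(\ep_1,\ep_2,1)$, so none is closed.

Let $X$ be the result of knot surgery with the trefoil on each $T_i$. Fintushel and Stern \cite[Section 1]{FS} show that $X$ is homeomorphic to $K3$ and has Seiberg--Witten invariant $\prod_i(t_i-1+t_i^{-1})$, where $t_i=\exp(2[T_i])$. So the basic classes span a subspace of dimension $3=b^+(X)$. Any symplectic form on $X$ is minimal, because the intersection form is even, and has $K^2=2\chi+3\sigma=0$. Theorem \ref{critthm} gives (1).

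Since the trefoil is fibered, each surgery is a symplectic sum, which leaves the form unchanged outside a small neighborhood of $T_i$. A bump function of $\mu$ supported away from these neighborhoods has no nonconstant periodic orbit. This gives (2).
\end{proof}

\subsection{Products with hyperbolic 3-manifolds}

\begin{proof}[Proof of Theorem \ref{hypthm}]
The manifold $S^1\times Y$ is aspherical and has $\chi=\sigma=0$, so any symplectic form on it is minimal with $K^2=0$. By Theorem \ref{critthm} it suffices to find, for each nonzero $\phi\in H^1(Y;\Q)$, a virtual basic class $[S^1]\times\gamma$ with $\gamma\in H_1(Y;\Q)$ and $\phi(\gamma)\ne0$.

By Agol's theorems \cite[Theorem 5.1]{Agol08}, \cite{Agol13}, there is a finite cover $p:\widetilde Y\to Y$ such that $p^*\phi$ lies in the closed cone over a fibered face of the Thurston norm ball. Let $e$ be the Euler class of the vertical tangent bundle of a fibration in that cone. On the closed cone, the Thurston norm is given by pairing with $-e$ \cite{Th86}. Since $\widetilde Y$ is hyperbolic, the norm of $p^*\phi$ is positive, so $e\cup p^*\phi\neq0$. The fibration gives a symplectic form on $S^1\times\widetilde Y$ whose first Chern class is the pullback of $e$ \cite{Th76}, and this class is basic \cite{T94}. We take $\gamma=p_*\mathrm{PD}(e)$.
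\end{proof}

\section{Proof of Theorem \ref{curvethm}}\label{curvesec}

\subsection{Setup and main argument}

Let $W$ be a closed connected oriented 4-manifold with a connected double cover, and let $\ell$ be the associated flat real line bundle. We call $\ell$-valued forms {\it twisted}; they are the anti-invariant forms on the cover. The space $H^2(W;\ell)$ has a nondegenerate intersection form, whose positive index we denote by $b^+_\ell$. Since $\chi$ and $\sigma$ are multiplicative under covers and $H^0(W;\ell)=0$,
\begin{equation}\label{bplus}
b_\ell^+(W)=\tfrac12(\chi(W)+\sigma(W))+\dim H^1(W;\ell).
\end{equation}

A {\it Real line bundle} is a hermitian line bundle on the cover with an antilinear isometric involution lifting the deck transformation $\iota$. Its Chern class lies in $H^2(W;\ell)$. Bundles of the form $L\otimes\iota^*\overline L$ realize a positive multiple of every rational class. A {\it Real spin$^c$ structure} is a spin$^c$ structure on the cover with such an involution of its spinor bundles, compatible with Clifford multiplication. We only consider invariant spinors and connections. Two such connections differ by $i$ times a twisted 1-form, and the Dirac operator on invariant spinors has real index
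\begin{equation}\label{index}
\ind(\s)=\tfrac14(c_1(\s)^2-\sigma(W)),
\end{equation}
this being the complex index on the cover. Where the cover is trivialized, all of these are ordinary objects on $W$.

The following lemma provides the manifold to be summed with $X$.

\begin{lemma}\label{Mlemma}
For each $b>1$ there is a closed connected oriented 4-manifold $M$, with a nontrivial $\ell$ and a Real spin$^c$ structure having $c_1=0$ in $H^2(M;\ell)$, that contains disjoint oriented tori $F_1,\dots,F_b$ of square zero over which $\ell$ is trivialized, such that:
\begin{enumerate}
\item The restriction $H^1(M;\ell)\to\bigoplus_iH^1(F_i;\R)$ is surjective.
\item The $F_i$ all represent the same nonzero class in $H_2(M;\ell)$.
\item $M$ is cut by disjoint closed hypersurfaces into pieces $M_0,\dots,M_m$, where $m+1=b^+_\ell(M)$. For a suitable metric, the completion of each $M_j$ by cylindrical ends carries a nonzero closed self-dual twisted form $\eta_j$ that decays exponentially with its derivatives.
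\item Each $F_i$ lies in the interior of $M_0$, and $\eta_0$ restricts to a positive area form on it.
\end{enumerate}
\end{lemma}

On a cylindrical end with coordinate $t$, the form $\eta_j$ has the exponentially decaying primitive $-\int_t^\infty\iota_{\partial_t}\eta_j\,dt$. Cutting off this primitive turns $\eta_j$ into a closed form on $M$. Hence the $F_i$ have equal $\eta_0$-area, and we rescale $\eta_0$ so that this area is $a$.

By the symplectic neighborhood theorem, both $\omega$ near $T_i$ and $\eta_0$ near $F_i$ can be written as
\[
a\,dx\wedge dy+d\mu\wedge d\theta,\qquad x,y,\theta\in\R/\Z.
\]
Here $\mu\ge0$ is the enclosed area in a normal disk of $T_i$. Near $F_i$ we reverse the signs of both polar coordinates, so that $-3\mu_0<\mu\le0$ for a fixed $\mu_0$. Replace each pair $T_i,F_i$ by a 3-torus $\{\mu=0\}$. The result is the fiber sum $W$ of $X$ and $M$, as in \cite{Gompf}. Extend $\ell$ trivially over $X^\circ=X-\bigcup T_i$, and extend $\eta_0$ by $\omega$. Put
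\[
U_0=X^\circ\cup\{-2\mu_0<\mu\le0\},\qquad O=\{-2\mu_0<\mu<-\mu_0\}\subset U_0.
\]
For $j\ge1$ choose a ball $U_j\subset M_j$ on whose closure $\eta_j\ne0$, and trivialize $\ell$ there.

Where $\eta_j\ne0$ we may replace the metric by any other for which $\eta_j$ is self-dual, since these form a bundle with contractible fibers. We arrange that each $(U_j,\eta_j)$ is almost K\"ahler, that the structure on $O$ is the standard flat one, and that on $V$ it is given by $J$. Choose functions $\chi_j$ with values in $[0,1]$ and compact support in $U_j$, such that $1-\chi_j$ is the fourth power of a smooth function. We require $\chi_0=1$ on $U_0-O$, and $\chi_j=1$ on a smaller ball $U_j'$ for $j\geq1$.

All choices on $(W-U_0)\cup O$ are made once and for all. The letter $c$ denotes positive constants that depend only on these choices and on $(X,\omega,a)$. Constants $c'$ may depend on everything except the large parameter $r$, which we now introduce.

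Put $R=\sqrt r$. Give $W$ the metric obtained by truncating all cylindrical ends at length $R$ and regluing. Cutting off primitives between distances $R-3$ and $R-2$ yields closed twisted forms $\eta_j^r$ on $W$ with disjoint supports. They are bounded in $L^1$ and $L^\infty$ as $r\to\infty$, and for some $\delta>0$
\begin{equation}\label{asd}
\|(\eta_j^r)^-\|_{L^2}\le ce^{-\delta R}.
\end{equation}

For a spin$^c$ connection $A$, let $f_A$ be $i/2$ times the curvature of its determinant, so that $[f_A]=\pi c_1$. An almost K\"ahler 4-manifold has a canonical spin$^c$ structure, with positive spinors $\Lambda^{0,0}\oplus\Lambda^{0,2}$, and a canonical connection whose Dirac operator is $\sqrt2(\bar\partial+\bar\partial^*)$. Let $f_j$ be the curvature form of this connection on $(U_j,\eta_j)$. The corresponding form for $(U_j,-\eta_j)$ is $-f_j$.

\begin{lemma}\label{Wlemma}
We have $b^+_\ell(W)=m+1$ and $|\int\chi_jf_j\wedge\eta_j|\le c$ for all $j$. For each $k\ge1$ there is a Real spin$^c$ structure $\s_k$ on $W$ with
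\[
\ind(\s_k)\ge k^2/c-c,\qquad|c_1(\s_k)\cdot[\eta_0^r]|\le ck,\qquad c_1(\s_k)\cdot[\eta_j^r]=0\ \ (j\ge1).
\]
\end{lemma}

Normalize the quadratic map $q$ from positive spinors to self-dual forms by the Weitzenb\"ock formula
\begin{equation}\label{weitz}
\langle D_A^*D_A\Psi,\Psi\rangle=\langle\nabla_A^*\nabla_A\Psi,\Psi\rangle+\tfrac14\scal|\Psi|^2-\langle f_A,q(\Psi)\rangle.
\end{equation}
Then $|q(\Psi)|=\sqrt2|\Psi|^2$, and $q(\Psi)$ is a twisted form when $\Psi$ is invariant. For $s=(s_0,\dots,s_m)\in[-r,r]^{m+1}$ we consider the equations
\begin{equation}\label{sw}
D_A\Psi=0,\qquad f_A^+=\nu_s-q(\Psi),\qquad\mbox{where }\nu_s=\sum_js_j(\eta_j^r)^+,
\end{equation}
in the structure $\s_k$.

Fix $j$ and a sign $\epsilon=\pm1$. On the almost K\"ahler manifold $(U_j,\epsilon\eta_j)$ we can write $\s_k$ as the canonical structure twisted by a line bundle $E$. Then $A$ corresponds to a connection $B$ on $E$ with curvature $f_B=iF_B=f_A-\epsilon f_j$, and we write
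\[
\Psi=\sqrt r(\alpha,\beta),\qquad\alpha\in\Omega^{0,0}(E),\quad\beta\in\Omega^{0,2}(E).
\]

In place of point constraints we use averages over balls. Let $D\subset U_j$ be a closed coordinate ball and $\cP$ the regularized Poincar\'e operator on its interior \cite{CM}. It satisfies $d\cP+\cP d=1$ in positive degrees, and is bounded from $L^2$ to $W^{1,2}$. Its kernel is $O(|x-y|^{-3})$, so it is bounded from $L^1$ to $L^p$ for $p<\frac43$. Its adjoint preserves compactly supported smooth forms, so it is continuous on distributions. Trivialize $E$ over $D$, write $B=d-i\zeta$, and set
\[
\Gamma_{D,\epsilon}(A,\Psi)=\int_De^{-i\cP\zeta}\alpha\ \in\C.
\]
This is the integral of $\alpha$ in the gauge where the connection form is $\cP f_B$.

The analysis is contained in three lemmas. In the first two, $k$ and the balls are fixed and $r$ is sufficiently large.

\begin{lemma}\label{existlemma}
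Given $n$ balls with $4n<\ind(\s_k)$, there is a solution of \eqref{sw} with $\max_j|s_j|=r$ and with $\Gamma_{D,\pm1}=0$ for each of the balls $D$.
\end{lemma}

\begin{lemma}\label{energylemma}
Every solution of \eqref{sw} satisfies
\begin{equation}\label{energy}
|\Psi|^2\le c'r,\qquad\int_W\left(|\nabla_A\Psi|^2+|f_A|^2\right)\le c'r.
\end{equation}
If $s_j=\epsilon r$, then also
\[
\epsilon\int\chi_jf_A\wedge\eta_j\le\epsilon\pi c_1(\s_k)\cdot[\eta_j^r]+c.
\]
\end{lemma}

\begin{lemma}\label{limitlemma}
Consider a sequence of solutions with $k$ fixed, $r\to\infty$ and $s_j=\epsilon r$. A subsequence of the forms $f_B/2\pi$ converges, as currents on $U_j$, to a curve $C$ holomorphic for the almost complex structure of $\epsilon\eta_j$. If $\Gamma_{D,\epsilon}=0$ along the sequence for a ball $D\subset U_j$, then $C$ meets $D$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{curvethm}]
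By Lemmas \ref{Wlemma} and \ref{energylemma}, any curve obtained from Lemma \ref{limitlemma} satisfies
\begin{equation}\label{area}
C(\chi_0\,\epsilon\eta_0)\le ck\quad\mbox{if }j=0,\qquad C(\chi_j\,\epsilon\eta_j)\le c\quad\mbox{if }j\ge1.
\end{equation}
For $j\geq1$, the ball $U_j'$ contains on the order of $\rho^{-4}$ disjoint balls of radius $2\rho$. By monotonicity, a curve meeting all the concentric balls of radius $\rho$ has area at least a constant times $\rho^{-2}$ in $U'_j$. Fix $\rho$ so small that this exceeds the second bound in \eqref{area}. Let $N_0$ be the total number of these smaller balls, for all $j\geq 1$. Then $N_0\le c$, independently of $k$.

Add $N$ small balls in $V$ around the given points. By Lemma \ref{Wlemma} there is $k\le c\sqrt N$ with $\ind(\s_k)>4(N+N_0)$. Lemma \ref{existlemma} gives solutions for $r\to\infty$, and along a subsequence $s_j=\epsilon r$ with $j$ and $\epsilon$ fixed. The limit curve meets all our balls in $U_j$, so the choice of $\rho$ forces $j=0$. Restrict the curve to $V$, and reverse its orientation if $\epsilon=-1$. We obtain a $J$-curve of area at most $c\sqrt N$ meeting the $N$ balls. Finally, shrink the balls to their centers and apply compactness.
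\end{proof}

\subsection{Proof of Lemma \ref{Mlemma}}

Let $P$ be an oriented pair of pants with boundary circles $\partial_0,\partial_1,\partial_2$. Choose a map $P\to S^1$, constant along collar lines near the boundary, that restricts to orientation-preserving diffeomorphisms on $\partial_1$ and $\partial_2$. It has degree $-2$ on $\partial_0$. Let $h:P\times S^1\to T^2$ be its product with the identity. Form $Q_0$ by identifying $z\in\partial_1\times S^1$ with $z'\in\partial_2\times S^1$ whenever $h(z')=-h(z)$.

The identification preserves boundary orientations. So $Q_0$ is nonorientable, and its orientation bundle $\ell$ changes sign across the glued torus. The same is true of $h^*dx$ and $h^*dy$. These therefore define closed twisted 1-forms on $Q_0$, which restrict to a basis of $H^1(\partial Q_0;\R)$.

Take $b$ copies of the double of $Q_0$, with middle tori $F_1,\dots,F_b$. Join them cyclically by connected sums, from the second half of each copy to the first half of the next, respecting chosen orientations away from the glued tori. Call the result $Q$ and its orientation bundle $\ell$. The twisted 1-forms extend over each double. After being made to vanish near the connected sum spheres by subtracting exact forms, they extend by zero over the other copies. So $H^1(Q;\ell)$ surjects onto $\bigoplus H^1(F_i;\R)$. Co-oriented along the cycle, the $F_i$ define classes in $H_2(Q;\ell)\cong H^1(Q;\R)$. These are equal because consecutive tori cobound, and nonzero because a loop around the cycle meets $F_i$ once.

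Let $M$ be the unit circle bundle of $\ell\oplus\R$ over $Q$, with $\ell$ pulled back. A section exhibits $Q$ as a retract of $M$. This gives (1) and (2), and the $F_i$ have trivial normal bundles. The tangent bundle of $M$ is pulled back from $TQ\oplus\ell$, which has $w_1=0$ and $w_2=w_2(Q)+w_1(Q)^2=0$. Hence $M$ is spin.

The class $w_1(\ell)$ has an integral lift, dual to the glued tori. So the double cover of $M$ carries a function $u$ to the unit circle with $u\circ\iota=-u$. If $\jmath$ is the quaternionic structure on the spinors of $M$, then $(z,\Psi)\mapsto(\iota z,u(z)\jmath\Psi)$ is antilinear and has square 1. This is the required Real spin$^c$ structure.

For (3) and (4) we separate the positive classes by stretching along the boundaries of neighborhoods of disjoint surfaces, a device also used in \cite{Scaduto}. Write $F$ for the class of the $F_i$ and put $m=b^+_\ell(M)-1$. Since $F\neq0$ and $F^2=0$, there are pairwise orthogonal rational classes $w,x_1,\dots,x_m$ of positive square with $w\cdot F>0$ and $x_j\cdot F=0$.

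The zero set of a generic invariant section of a Real line bundle represents a multiple of $x_j$ by a surface $\Sigma_j$ whose orientation bundle is identified with $\ell$. Intersection points of such surfaces have signs. Taking $j=1,\dots,m$ in turn, remove the intersections of $\Sigma_j$ with the $F_i$ and the earlier surfaces in pairs, by tubing $\Sigma_j$ along arcs in them. Then make $\Sigma_j$ connected by further tubes. Let $M_j$ be a tubular neighborhood of $\Sigma_j$, and $M_0$ the closure of the complement of these. The class $w$ restricts to zero in $H^2(M_j;\ell)\cong\R$, so it has a representative supported in the interior of $M_0$.

On a manifold with cylindrical ends, a compactly supported closed 2-form $\varsigma$ decomposes orthogonally as $\varsigma=\eta+\vartheta$, where $\eta$ is $L^2$ harmonic and $\vartheta$ is an $L^2$ limit of differentials of compactly supported forms. The forms $\eta^\pm$ are closed and decay exponentially \cite{APS}. They are orthogonal to $\vartheta$, and $\|\vartheta^+\|=\|\vartheta^-\|$ by Stokes' theorem. Consequently
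\begin{equation}\label{hodge}
\int\varsigma\wedge\varsigma=\|\eta^+\|^2-\|\eta^-\|^2,\qquad\|\varsigma-\eta^+\|^2\le2\|\varsigma^-\|^2.
\end{equation}
All this applies to twisted forms by passing to the cover. For $j\ge1$ take $\varsigma$ to be a Thom form of $\Sigma_j$. Then $\eta_j=\eta^+$ is nonzero.

On $M_0$, choose $\varsigma_0$ representing a positive multiple of $w$ and equal to $dx\wedge dy$ on a neighborhood $T^2\times D^2$ of each $F_i$. Take a metric in which each of these neighborhoods contains a flat cylinder $T^2\times S^1\times[0,\rho]$ surrounding $F_i$, and which is otherwise independent of $\rho$. Choose the coordinates so that $dx\wedge dy+dt\wedge d\theta$ is self-dual there. Obtain $\varsigma$ from $\varsigma_0$ by adding $\phi(t)\,dt\wedge d\theta$ on each cylinder, where $\phi$ is a cutoff supported in $(0,\rho)$ and equal to 1 on $[1,\rho-1]$.

Then $\|\varsigma^-\|$ is bounded independently of $\rho$, and by \eqref{hodge} so is $\|\varsigma-\eta^+\|$. Over $[1,\rho-1]$ the form $\varsigma-\eta^+$ is closed and self-dual, hence harmonic. Each cylinder has a unit segment on which its $L^2$ norm is $O(\rho^{-1/2})$, and in the middle of that segment it is therefore uniformly small. For large $\rho$, the form $\eta_0=\eta^+$ is positive on a parallel copy of $F_i$ located there. We replace $F_i$ by this copy.\qed

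\subsection{Proof of Lemma \ref{Wlemma}}

Put $M^\circ=M-\bigcup F_i$ and $\beta_M=\dim H^1(M;\ell)$. Since the $T_i$ are independent, $H^1(X^\circ;\R)=H^1(X;\R)$. By Lemma \ref{Mlemma}(2), the space $H^1(M^\circ;\ell)$ has dimension $\beta_M+b-1$, and its periods on the $b$ meridians fill a hyperplane. By Lemma \ref{Mlemma}(1), its image in the first cohomology of the $b$ three-tori contains all classes vanishing on the meridians. This image thus has dimension $3b-1$ and contains the image of $H^1(X^\circ;\R)$. The Mayer--Vietoris sequence, in which degree zero contributes $b-1$, gives
\[
\dim H^1(W;\ell)=(b-1)+b_1(X)+(\beta_M+b-1)-(3b-1)=b_1(X)+\beta_M-b-1.
\]
Both $\chi$ and $\sigma$ add under the sum, and $\frac12(\chi(X)+\sigma(X))=1-b_1(X)+b$. So \eqref{bplus} gives $b^+_\ell(W)=b^+_\ell(M)=m+1$.

Over $O$, the Real spin$^c$ structure of $M$ is isomorphic to the canonical structure, since both have $c_1=0$ and $H^2(T^3;\Z)$ is torsion-free. Fix an isomorphism and glue in the canonical structure of $U_0$ to obtain $\s_0$. Let $A_0$ be a connection that is canonical on $U_0$, fixed on the rest of $W$, and has $f_{A_0}=0$ on the necks and on $M_1,\dots,M_m$. The form $f_0$ vanishes on $O$. We claim that
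\begin{equation}\label{chern}
\int_{U_0}f_0\wedge f_0=\pi^2K^2,\qquad\int_{U_0}f_0\wedge\eta_0=-\pi(K\cdot[\omega]+ab).
\end{equation}
These integrals are unaffected by compactly supported changes of the almost complex structure, so we may assume it is the flat one on $\{-2\mu_0<\mu<\mu_1\}$ for some small $\mu_1>0$. The section $\partial_x\wedge\partial_\theta$ that trivializes the anticanonical bundle there vanishes to first order along $T_i$ when viewed in $X$. Hence $f_0/\pi$, extended by zero, represents $-K-\sum[T_i]$ on $X$. Since $K\cdot T_i=T_i\cdot T_j=0$, the claim follows. This bounds $\int\chi_0f_0\wedge\eta_0$, and for $j\ge1$ the integral involves only fixed data.

Next choose a Real line bundle on $M$ whose class is a positive multiple of $w$ and has degree $na$ on the $F_i$, for an integer $n>0$. Give it a connection with $iF=2\pi\gamma$, where $\gamma$ is supported in the interior of $M_0$ and equals $n\eta_0$ on $\{\mu>-2\mu_0\}$. On $X$ choose a line bundle and connection with $iF=2\pi n\omega$. The restrictions to $F_i$ and $T_i$ differ by a flat connection. By Lemma \ref{Mlemma}(1) we can make them isomorphic for all $i$ by adding a closed twisted 1-form on $M$. Near the tori, each connection is then the pullback from $T^2$ plus $-2\pi in\mu\,d\theta$. So the two glue to a Real line bundle $L$ on $W$, whose class is represented by the extension of $\gamma$ by $n\omega$.

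Put $\s_k=\s_0\otimes L^k$, so that $c_1(\s_k)$ is represented by $f_{A_0}/\pi+2k\gamma$. This form vanishes on the support of $\eta_j^r$ for $j\ge1$. By \eqref{chern}, the numbers $c_1(\s_0)^2$, $c_1(\s_0)\cdot[\gamma]$ and $c_1(\s_0)\cdot[\eta_0^r]$ depend only on $(X,\omega,a)$ and the fixed data. The same is true of $[\gamma]\cdot[\eta_0^r]$, of $\sigma(W)$, and of
\[
[\gamma]^2=n^2[\omega]^2+\int_M\gamma\wedge\gamma>0.
\]
The remaining assertions follow from \eqref{index}.\qed

\subsection{Proof of Lemma \ref{existlemma}}

This is wall-crossing for families \cite{LL2}, in a Borsuk--Ulam form like that of \cite{BF}. Fix a connection $A_*$ and write $A=A_*-i\zeta$, with $\zeta$ a coexact twisted 1-form. Let $\Gamma$ collect the constraints, with values in $\R^{4n}$. Consider
\[
\Theta(\zeta,s,\Psi)=\left(f_A^+-\nu_s+q(\Psi),\ D_A\Psi,\ \Gamma(A,\Psi)\right),
\]
using $W^{3,2}$ norms on the domain and $W^{2,2}$ norms on the target. This map is a compact perturbation of the linear map $(d^+\zeta-\nu_s,\,D_{A_*}\Psi,\,0)$. It is equivariant for the involutions that reverse the signs of $\Psi$ and of the last two components.

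For large $r$ the classes $[\eta_j^r]$ are orthogonal with positive squares. By Lemma \ref{Wlemma} they span a maximal positive subspace, which projects isomorphically onto the self-dual harmonic forms. Hence $(\zeta,s)\mapsto d^+\zeta-\nu_s$ is an isomorphism. On the fixed subspace $\{\Psi=0\}$, with $s$ ranging over $\R^{m+1}$, the map $\Theta$ is therefore an affine isomorphism onto the fixed subspace of the target. At its zero we have
\[
s_j\|(\eta_j^r)^+\|^2=\pi c_1(\s_k)\cdot[\eta_j^r]+\langle f_A^-,(\eta_j^r)^-\rangle_{L^2},\qquad\|f_A^-\|^2=\|\nu_s\|^2-\pi^2c_1(\s_k)^2.
\]
With \eqref{asd} this gives $|s|\le c'+c'e^{-\delta R}|s|$. So for large $r$ the zero lies over the interior of the cube $[-r,r]^{m+1}$.

By the usual compactness theorem \cite{Morgan}, applied on the double cover, the zeros of $\Theta$ over the cube are smooth and form a bounded set. Let $\Omega$ be the product of the open cube with a ball in the variables $(\zeta,\Psi)$ large enough to contain them. If the lemma fails, $\Theta$ has no zero on $\partial\Omega$.

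Let $d=\ind(\s_k)-4n>0$, and enlarge the target by a summand $\R^d$ on which the involution is $-1$. Then $\Theta'=(\Theta,0)$ is an equivariant compact perturbation of an equivariant linear isomorphism, so it has a Leray--Schauder degree on $\Omega$. The degree is zero, because $\Theta'$ omits the values $(0,v)$ with $v\neq0$. On the other hand, the degree of a map equivariant for a linear involution is congruent mod 2 to the degree of its restriction to the fixed subspace, since the remaining zeros occur in pairs. The latter degree is $\pm1$, a contradiction.\qed

\subsection{Proof of Lemma \ref{energylemma}}

Write $f=f_A$ and $\Delta=d^*d$. For a solution, \eqref{weitz} reads
\[
\tfrac12\Delta|\Psi|^2+|\nabla_A\Psi|^2+\tfrac14\scal|\Psi|^2=\langle f^+,q(\Psi)\rangle.
\]
The right side equals $\langle\nu_s,q(\Psi)\rangle-2|\Psi|^4$, so the maximum principle gives $|\Psi|^2\le c'r$. It also equals $\langle f^+,\nu_s\rangle-|f^+|^2$.

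Let $0\le\varphi\le1$ be a smooth function with $|\Delta\varphi|+\varphi|\scal|\le\Lambda\sqrt\varphi$. Multiply by $\varphi$, integrate, and use $|\Psi|^2\le|\nu_s|+|f^+|$. After absorbing the term $\Lambda\sqrt\varphi|f^+|$ we obtain
\begin{equation}\label{local}
\int\varphi\left(|\nabla_A\Psi|^2+\tfrac12|f^+|^2\right)\le\int\varphi f\wedge\nu_s+\int_{\operatorname{supp}\varphi}\left(\Lambda|\nu_s|+\Lambda^2\right).
\end{equation}

First take $\varphi=1$ and $\Lambda=c'$. The volume of $W$ is $O(R)$, so the last term is at most $c'r$. Since the $\eta_j^r$ are closed, \eqref{asd} gives
\[
\int f\wedge\nu_s\le c'r+c're^{-\delta R}\|f^-\|.
\]
Together with $\|f^-\|^2=\|f^+\|^2-\pi^2c_1(\s_k)^2$, this proves \eqref{energy}.

Now suppose $s_j=\epsilon r$. Take $\varphi=(1-\chi_j)\varphi_j^4$, where $\varphi_j$ equals 1 on the $j$th piece out to distance $R-2$ along its necks, and falls to 0 in a fixed manner by distance $R-1$. The support of $\varphi$ lies in $(W-U_0)\cup O$, where all data are fixed apart from the length of the necks. So we may take $\Lambda=c$, and the last term of \eqref{local} is at most $cr$.

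On this support $\nu_s=\epsilon r(\eta_j^r)^+$. By \eqref{asd} and \eqref{energy}, replacing $(\eta_j^r)^+$ by $\eta_j^r$ changes $\int\varphi f\wedge\nu_s$ by $o(1)$ as $r\to\infty$. The left side of \eqref{local} is nonnegative, so for large $r$
\[
\epsilon\int(1-\chi_j)f\wedge\eta_j^r\ge-c.
\]
Subtracting this from $\epsilon\int f\wedge\eta_j^r=\epsilon\pi c_1(\s_k)\cdot[\eta_j^r]$ finishes the proof.\qed

\subsection{Proof of Lemma \ref{limitlemma}}

Taubes's convergence theorems \cite{T96,T99} make global assumptions on the perturbing form that ours does not satisfy. We give a local argument, using Jacobians as in Ginzburg--Landau theory \cite{JS,PPS}. Write $\omega=\epsilon\eta_j$, $J$ for its almost complex structure, $f=f_B$, and $\psi=(\alpha,\beta)$. Norms are taken over compact subsets of $U_j$. By \eqref{energy}, $\psi$ is bounded in $L^\infty$, and $\nabla\psi$ and $r^{-1/2}f$ are bounded in $L^2$.

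The $(0,2)$ component of $D_A^*D_A\Psi=0$, combined with \eqref{sw}, is
\[
\nabla^*\nabla\beta+2r(1+|\psi|^2)\beta=O(|\nabla\psi|+1).
\]
Pairing with $\chi^2\beta$ for a cutoff $\chi$ gives $\|\chi\nabla\beta\|^2+r\|\chi\beta\|^2\le c'\|\chi\beta\|$. So $r\beta$ is bounded in $L^2$ and $\nabla\beta\to0$ in $L^2$. By the Dirac equation, $\bar\partial_B\alpha\to0$ in $L^2$.

The curvature equation says that
\[
\langle f,\omega\rangle=2r(1-|\alpha|^2+|\beta|^2)+O(1),\qquad|f^{0,2}|\le c'(r|\beta|+1).
\]
Thus $f^{0,2}$ and $\langle f,\omega\rangle-2r(1-|\alpha|^2)$ are bounded in $L^2$. It follows that $r^{1/2}(1-|\alpha|^2)$ is bounded in $L^2$.

Put $\vartheta=\im(\bar\alpha\nabla\alpha)$. Differentiating gives
\[
f=G-d\vartheta,\qquad G=(1-|\alpha|^2)f+\im(\overline{\nabla\alpha}\wedge\nabla\alpha).
\]
Here $G$ is bounded in $L^1$ and $\vartheta$ in $L^2$. Moreover $\vartheta=-\frac12d|\alpha|^2\circ J+O(|\bar\partial_B\alpha|)$, so $\vartheta\to0$ as a distribution. Along a subsequence, $f/2\pi$ and $G/2\pi$ therefore converge to the same closed current $C$ of locally finite mass.

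Up to an error tending to zero in $L^1$, the second term of $G$ is the nonnegative $(1,1)$-form $\im(\overline{\partial_B\alpha}\wedge\partial_B\alpha)$. Up to such an error, the first term is a $(1,1)$-form whose inner product with $\omega$ is $2r(1-|\alpha|^2)^2$. Hence $C$ has type $(1,1)$, and $C(\chi\omega)\ge0$ for all $\chi\ge0$.

To see that $C$ is integral, work on a coordinate ball $D$ in the gauge where the connection form is
\[
\zeta=\cP f=\cP G-\vartheta+d\cP\vartheta.
\]
Fix $1<p<\frac43$. Then $\zeta$ is bounded in $L^p$, and so is $d\alpha=\nabla\alpha+i\zeta\alpha$. Along a further subsequence $\alpha$ converges to a map $u:D\to S^1$, weakly in $W^{1,p}$ and strongly in $L^{p'}$ for every finite $p'$. Passing to the limit in $\vartheta=\im(\bar\alpha\,d\alpha)-|\alpha|^2\zeta$ shows that $\zeta$ converges weakly to $\im(\bar u\,du)$. Therefore
\begin{equation}\label{jac}
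2\pi C=d\im(\bar u\,du),\qquad\im(\bar u\,du)=2\pi\cP C.
\end{equation}
For any $u\in W^{1,1}(D,S^1)$, the current $\frac1{2\pi}d\im(\bar u\,du)$ is the boundary, in the interior of $D$, of a rectifiable 3-current with integer multiplicities \cite{ABO}. Since $C$ has finite mass, it is integral by the boundary rectifiability theorem \cite[4.2.16]{Federer}. Its tangent planes are complex because it has type $(1,1)$, and positively oriented because $C(\chi\omega)\geq0$. So $C$ is a $J$-curve.

Finally, suppose $C$ misses $D$. Then \eqref{jac} shows that $u$ is a constant of modulus one. Hence $\Gamma_{D,\epsilon}=\int_D\alpha$ has a nonzero limit, and cannot vanish along the sequence.\qed

\end{document}
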